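\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{quest}{Question}
\newtheorem*{ex}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zt}{\mathbb{Z}[t^{\pm1}]}
\newcommand{\hc}{\mathcal{H}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\oq}{\mathcal{O}_q(M_{m,n})}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\epf}{\qed\vskip 2mm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\PIso}{PIso}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\GK}{GKdim}

\title[Primitive quotients and symplectic leaves]{Primitive quotients of quantum matrices and their symplectic leaves}
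\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the orbit method for generic quantum matrices classifies the primitive quotients and the isomorphisms between them. Two primitive quotients are isomorphic if and only if the closures of the corresponding symplectic leaves are isomorphic Poisson varieties, and the two kinds of isomorphisms correspond bijectively. Inverting the normal elements of a primitive quotient gives a simple algebra. We show that the derived category of this algebra determines the leaf, and that its automorphism group is the group of symplectomorphisms of the leaf. The proofs go through a $q$-analogue of the Belov-Kanel--Kontsevich conjecture, which we establish for all skew-symmetric quantum upper cluster algebras with a reddening sequence.
\end{abstract}
\maketitle

\section{Introduction}

Dixmier's approach to the representations of an infinite dimensional algebra begins with a list of its primitive ideals. Such a list sorts the irreducible representations into families, one for each primitive quotient, but it does not say when two families are really the same. For this one has to classify the primitive quotients, up to isomorphism and up to Morita equivalence. For the enveloping algebra of $\mathfrak{sl}_2$ these problems were solved by Dixmier \cite{Dix} and Hodges \cite{Hod}.

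We consider them here for the algebra $\oq$ of quantum matrices, where $q\in\C^*$ is not a root of unity. The list of primitive ideals is known. By the work of Goodearl and Letzter \cite{GL} and Cauchon \cite{Cau}, they fall into finitely many orbits under a torus $\hc$, and the orbits are indexed by Cauchon diagrams. The orbits consisting of a single ideal, the primitive $\hc$-primes, were counted for $m=2$ in \cite{BLN}. Bell, Launois and Lutley \cite{BLL} counted them for $m=3$ and obtained a linear recurrence for each $m$, and the enumeration was completed in \cite{BCL}. The same diagrams index the $\hc$-orbits of symplectic leaves in the Poisson variety of $m\times n$ matrices \cite{BGY,GLL}, and in this way each primitive ideal $P$ is attached to a leaf $\Omega(P)$.

One would like to regard the quotient $A(P)=\oq/P$ as the quantization of the closure $\ov{\Omega(P)}$. Likewise, the algebra $S(P)$ obtained by inverting all nonzero normal elements of $A(P)$ should be the quantization of the leaf itself. This algebra is simple, and it acts on every irreducible representation with annihilator $P$. However, the correspondence between ideals and leaves is defined through coordinates, and nothing in its definition suggests that the algebra depends only on the abstract Poisson variety, or the variety only on the abstract algebra. Our first theorem says that both statements are true. We write $\Iso$ for the set of algebra isomorphisms and $\PIso$ for the set of Poisson algebra isomorphisms.

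\begin{thm}\label{main1}
Let $P$ and $P'$ be primitive ideals of $\oq$ and $\co_q(M_{m',n'})$, with symplectic leaves $\Omega$ and $\Omega'$. There are bijections, compatible with composition,
$$\Iso\big(A(P'),A(P)\big)\cong\PIso\big(\co(\ov{\Omega'}),\co(\ov\Omega)\big),\qquad
\Iso\big(S(P'),S(P)\big)\cong\PIso\big(\co(\Omega'),\co(\Omega)\big).$$
In particular, $A(P)\cong A(P')$ if and only if $\ov\Omega$ and $\ov{\Omega'}$ are isomorphic Poisson varieties, and the automorphism group of $S(P)$ is isomorphic to the group of algebraic symplectomorphisms of $\Omega$.
\end{thm}

The last assertion is the analogue for $S(P)$ of the statement conjectured by Belov-Kanel and Kontsevich \cite{BK} for the Weyl algebras. The theorem covers the primitive quotients of $\co_q(SL_n)$, which is a factor of $\co_q(M_{n,n})$. Our second theorem recovers the leaf from the representations alone.

\begin{thm}\label{main2}
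With the same notation, the following are equivalent:
\begin{enumerate}
\item $S(P)$ and $S(P')$ are derived equivalent;
\item $S(P)$ and $S(P')$ are Morita equivalent;
\item $S(P)$ and $S(P')$ are isomorphic;
\item $\Omega$ and $\Omega'$ are isomorphic symplectic varieties.
\end{enumerate}
Every two-sided tilting complex between $S(P)$ and $S(P')$ is, up to shift, given by an isomorphism. If $A(P)$ and $A(P')$ are derived equivalent, then these conditions hold. If moreover $\ov\Omega$ and $\ov{\Omega'}$ are normal, as is the case for primitive $\hc$-primes, then $A(P)\cong A(P')$.
\end{thm}

The closest earlier results that we know are Yakimov's determination of the automorphisms of $\co_q(M_{n,n})$ itself \cite{Yak}, and the computations of Picard groups by Stafford \cite{Sta} for the first Weyl algebra, by Berest, Ramadoss and Tang \cite{BRT} for the quantum torus of rank two, and by Tikaradze \cite{Tik} for tensor products of such tori.

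We obtain both theorems from a result on cluster algebras, which applies well beyond quantum matrices. The terminology is explained in \S\ref{theta}.

\begin{thm}\label{main3}
Let $\cU$ and $\cU'$ be skew-symmetric quantum upper cluster algebras over $\Zt$, with frozen variables inverted, whose quivers have reddening sequences. Let $U_\sigma$ and $U'_\sigma$ denote their specializations at $t=\sigma\in\C^*$. If $\tau$ is not a root of unity, then there is a bijection $\Iso(U'_\tau,U_\tau)\cong\PIso(U'_1,U_1)$, compatible with composition.
\end{thm}

The idea is that an isomorphism, whether quantum or Poisson, has to preserve inclusions of Newton polytopes. It therefore sends cluster variables to multiples of theta functions, and this allows us to rebuild it over $\Zt$. The main outside inputs are the quantum theta bases of Davison and Mandel \cite{DM} and the valuative independence theorem of Cheung, Magee, Mandel and Muller \cite{CMMM}. That classical theta functions are intrinsic to a smooth affine cluster variety was shown, by other means, by Keel and Yu \cite{KY}. Valuations were used to study Poisson isomorphisms in \cite{HTWZ}, and the passage to centres at roots of unity in \S\ref{bimod} follows the method of \cite{Tik}.

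In \S\ref{diagrams} we recall how diagrams describe primitive ideals and leaves, and in \S\ref{theta} we collect what we need about theta functions. Theorem \ref{main3} is proved in \S\ref{iso}. In \S\ref{bimod} we show that bimodules of rank one come from isomorphisms. In \S\ref{seed} we construct theta bases for $A(P)$ and $S(P)$, and in \S\ref{proofs} we deduce Theorems \ref{main1} and \ref{main2}.

We use the following conventions. Isomorphisms, bimodules and equivalences are linear over the base ring, which is $\C$ unless another is specified. We fix a square root $\tau$ of $q$. Given a lattice $M$ with an integral skew-symmetric form $\Lambda$, the \emph{quantum torus} $\cT$ is the $\Zt$-algebra with basis $\{z^a\}_{a\in M}$ and product $z^az^b=t^{\Lambda(a,b)}z^{a+b}$. For a nonzero element $\sigma$ of a field $F$, we write $T_\sigma$ for the $F$-algebra obtained by setting $t=\sigma$, and $D_\sigma$ for its division ring of fractions. We give $T_1$ the Poisson bracket $\{z^a,z^b\}=\Lambda(a,b)z^{a+b}$, which is the limit of commutators divided by $t^2-1$.

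\section{Diagrams and primitive ideals}\label{diagrams}

In this section we describe the correspondence between primitive ideals and leaves. The algebra $R=\oq$ has generators $Y_{ij}$, with $1\le i\le m$ and $1\le j\le n$. For $i<k$ and $j<l$ the relations are
$$Y_{ij}Y_{il}=qY_{il}Y_{ij},\quad Y_{ij}Y_{kj}=qY_{kj}Y_{ij},\quad [Y_{il},Y_{kj}]=0,\quad [Y_{ij},Y_{kl}]=(q-q^{-1})Y_{il}Y_{kj},$$
the first being imposed in every row and the second in every column. Dividing commutators by $q-1$ and letting $q\to1$ gives a Poisson bracket on $\co(M_{m,n})$. The torus $\hc=(\C^*)^{m+n}$ acts on both algebras by scaling rows and columns.

\begin{defn}
A \emph{Cauchon diagram} $C$ is an $m\times n$ grid of black and white squares in which no black square has both a white square to its left in its row and a white square above it in its column. Let $M_C$ be the lattice with a basis $\{\ve_s\}$ indexed by the white squares. Its \emph{skew-adjacency form} $\Lambda$ is the skew-symmetric form with $\Lambda(\ve_s,\ve_u)=1$ if $s$ is to the left of $u$ in the same row or above $u$ in the same column, and $\Lambda(\ve_s,\ve_u)=0$ if $s$ and $u$ share no row or column. We let $L_C$ denote the kernel of $\Lambda$.
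\end{defn}

From each white square draw a line to the right edge of the grid and a line to the bottom edge. Direct the horizontal edges to the left and the vertical edges downwards. The result is a planar graph, with a source to the right of each row and a sink below each column. Give a vertical edge from $u$ to $u'$ the weight $\ve_u-\ve_{u'}$, where $\ve_{u'}=0$ if $u'$ is a sink, and give horizontal edges weight $0$. The weight $\wt(\gamma)$ of a path is the sum of the weights of its edges. In the quantum torus of $M_C$, put
$$p_{ij}=\sum_\gamma z^{\wt(\gamma)},$$
where $\gamma$ runs over the paths from the source of row $i$ to the sink of column $j$. If $\gamma$ turns at $s_1,\dots,s_{2k+1}$, then $z^{\wt(\gamma)}=z^{\ve_{s_1}}z^{-\ve_{s_2}}\cdots z^{\ve_{s_{2k+1}}}$, since the powers of $t$ from consecutive turns cancel. Thus the $p_{ij}$ are the path sums of Casteels \cite{Cas}.

\begin{thm}\label{quantum}
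The assignment $Y_{ij}\mapsto p_{ij}$ defines a homomorphism $\pi_C:R\to T_\tau$.
\begin{enumerate}
\item For $\chi\in\Hom(L_C,\C^*)$, let $P_{C,\chi}$ be the kernel of $R\to T_\tau/(z^b-\chi(b):b\in L_C)$. Every primitive ideal of $R$ occurs exactly once among the $P_{C,\chi}$. For fixed $C$ they form one $\hc$-orbit of primitive ideals.
\item A quantum minor lies in $\ker\pi_C$ if and only if there is no system of disjoint paths from its rows to its columns, and these minors form a Gr\"obner basis of $\ker\pi_C$. In particular, the Hilbert series of $\pi_C(R)$ is independent of $q$.
\item If $P\subsetneq Q$ are prime ideals of $R$, then $Q/P$ contains a nonzero normal element of $R/P$.
\end{enumerate}
\end{thm}
\pf See \cite{Cas} for $\pi_C$, and \cite[Theorem 4.4.1]{Cas} for the Gr\"obner basis. See \cite{GL,Cau,BL} for (1) and \cite{Cau} for (3). \epf

In particular, $P_{C,\chi}$ is an $\hc$-prime exactly when $L_C=0$, which is the criterion used in \cite{BLL}. Setting $t=1$ gives a Poisson homomorphism $\co(M_{m,n})\to T_1$. Its image is the coordinate ring of a Poisson subvariety $X_C$ of $M_{m,n}$. This is the intersection of a positroid variety with the big cell of a Grassmannian, and the $p_{ij}$ are Postnikov's boundary measurements \cite{Post}.

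\begin{thm}\label{classical}
The variety $X_C$ is normal. It contains the open positroid variety $X_C^\circ$ as the locus where a certain product $c$ of minors is nonzero. The varieties $X_C^\circ$ are the $\hc$-orbits of symplectic leaves in $M_{m,n}$, and the leaves are irreducible locally closed subvarieties.
\end{thm}
\pf See \cite{KLS} for the first two statements and \cite{BGY,GLL} for the last. \epf

For $P=P_{C,\chi}$ we define $\Omega(P)\subseteq X_C^\circ$ by the equations $z^b=\chi(b)$, $b\in L_C$. We check in Proposition \ref{quotient} that this is a leaf.

\begin{ex}
Let $C$ be the white $2\times2$ diagram. Then $p_{11}=z^{\ve_{11}}+z^{\ve_{12}-\ve_{22}+\ve_{21}}$, and $p_{ij}=z^{\ve_{ij}}$ otherwise. The lattice $L_C$ is spanned by $\ve_{11}+\ve_{22}$ and $\ve_{12}-\ve_{21}$. For $\chi=1$ the leaf is the surface $Y_{11}Y_{22}=1+Y_{12}^2$, $Y_{21}=Y_{12}\ne0$.
\end{ex}

\section{Theta functions and Newton polytopes}\label{theta}

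In this section we recall the facts about cluster algebras on which our argument depends.

\begin{defn}
A (skew-symmetric) \emph{seed} consists of a lattice $M$ with a basis $\{e_i\}_{i\in I}$, an integral skew-symmetric form $\Lambda$, and vectors $y_k\in M$ indexed by a subset $K\subseteq I$, such that for some integer $d>0$ we have
\begin{equation}\label{compat}
\Lambda(y_k,\,\cdot\,)=d\,e_k^*\qquad(k\in K).
\end{equation}
Here $\{e_i^*\}$ is the dual basis. The \emph{quiver} of the seed is given by the skew-symmetric matrix $(e_j^*(y_k))_{j,k\in K}$. We call the seed \emph{good} if its quiver has a reddening, or green-to-red, sequence. A vector is \emph{frozen} if it is killed by $e_k^*$ for all $k\in K$.
\end{defn}

By (\ref{compat}) the $y_k$ form a basis of the sublattice $Y$ that they span. The initial cluster variables are $x_i=z^{e_i}$. Mutation at $k\in K$ replaces $x_k$ by
$$\tilde x_k=z^{a_k}+z^{a_k+y_k},\qquad a_k=-e_k+\sum_i\max(0,-e_i^*(y_k))\,e_i,$$
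and produces a new seed with quantum torus $\cT_k$. We also write $\cT_0=\cT$. The \emph{cluster monomials} of a seed are its monomials $z^a$ with $e_k^*(a)\ge0$ for all $k\in K$. The \emph{quantum upper cluster algebra} $\cU$ is the intersection of the tori of all seeds obtained by repeated mutation. By \cite[Theorem 5.1]{BZ},
\begin{equation}\label{upper}
\cU=\cT_0\cap\bigcap_{k\in K}\cT_k.
\end{equation}
For $\sigma\in F^*$ we put $U_\sigma=\cU\otimes_{\Zt}F$.

A homomorphism $w:M\to\mathbb{R}$ defines a valuation $v_w$ on $D_\sigma$ by
$$v_w\Big(\sum c_az^a\Big)=\min\{w(a):c_a\neq0\}.$$
We call $w$ and $v_w$ \emph{generic} if $w$ is injective. In this case each nonzero element of $D_\sigma$ has an \emph{initial term} $\lambda z^a$, and initial terms are multiplicative. We write
$$f\preceq h\quad\text{if}\quad v_w(f)\ge v_w(h)\ \text{ for all generic }w.$$
For $f,h\in T_\sigma$ this says that the Newton polytope of $f$ is contained in that of $h$. We use the same notions over $\Zt$, by taking $F=\mathbb{Q}(t)$.

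We shall often use the following observation. If a valuation $v$ is trivial on $F$ and $w(a)=v(z^a)$ is injective, then $v=v_w$, because the terms of a Laurent polynomial have distinct values. For instance, the initial exponents of $\tilde x_k$ and of the $x_i$ with $i\neq k$ form a basis of $M$. It follows that $\cT_0$ and $\cT_k$ define the same generic valuations, and hence the same relation $\preceq$. Taking initial exponents is an isometry from the lattice of $\cT_k$ to $M$.

\begin{thm}\label{basis}
For a good seed, $\cU$ has a $\Zt$-basis $\{\theta_g\}_{g\in M}$ of \emph{theta functions} with the following properties.
\begin{enumerate}
\item We have $\theta_g=\sum_{r\in\mathbb{N}^K}c_{g,r}\,z^{g+\sum r_ky_k}$ with $c_{g,0}=1$. The coefficient $c_{g,r}\in\mathbb{N}[t^{\pm1}]$ is invariant under $t\mapsto t^{-1}$, and it depends only on $r$, $d$, the quiver and the numbers $e_k^*(g)$ with $k\in K$.
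\item For each generic $w$, the initial exponents of the $\theta_g$ are pairwise distinct and the initial coefficients are equal to $1$.
\end{enumerate}
\end{thm}
\pf A reddening sequence gives a large cluster complex, so the classical theta functions form a basis and there are enough global monomials \cite[\S8]{GHKK}. The quantum basis and (1) are then provided by \cite[Theorems 1.1 and 1.2]{DM}; the last clause of (1) is visible in the definition by broken lines.

By positivity and the symmetry in (1), it suffices to know (2) at $t=1$. There the first assertion is the valuative independence theorem \cite[Theorems 1.1 and 3.7]{CMMM}. Moreover, the initial term comes from a unique broken line, which is taut \cite[Theorem 3.5]{CMMM}: at each wall it bends either not at all or maximally. The wall functions have the form $(1+z^a)^j$ by \cite[Theorem 1.13]{GHKK}, so the coefficient of this line is $1$. See also the discussion of Newton polytopes in \cite{CMMM}. \epf

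Thus $U_\sigma$ is a subalgebra of $T_\sigma$ graded by $M/Y$, the theta functions are homogeneous, and their Newton polytopes do not depend on $F$ or $\sigma$.

\begin{defn}
A nonzero element $f\in U_\sigma$ is \emph{minimal} if every $h\in U_\sigma$ with $h\preceq f$ is a scalar multiple of $f$.
\end{defn}

\begin{lem}\label{minimal}
Suppose that the seed is good.
\begin{enumerate}
\item If $\theta_g$ occurs in the expansion of $f\in U_\sigma$, then $\theta_g\preceq f$.
\item Every minimal element is a multiple of a theta function, and whether $\theta_g$ is minimal does not depend on $F$ or $\sigma$.
\item The cluster monomials of $\cT_0$ and of each $\cT_k$ are minimal.
\end{enumerate}
\end{lem}
\pf By Theorem \ref{basis}(2), initial terms cannot cancel in a linear combination of theta functions. This gives (1). It follows that the minimal elements are the multiples of those $\theta_g$ whose Newton polytope contains that of no other theta function, which gives (2). For (3), note that $U_\sigma$ lies in the specialization of $\cT_k$, where the Newton polytope of a monomial is a point. \epf

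\section{Isomorphisms of quantum cluster algebras}\label{iso}

In this section we prove Theorem \ref{main3}. We fix two good seeds and mark everything attached to the second with a prime.

\begin{defn}
An isomorphism $\phi:D'_\sigma\to D_\sigma$ is \emph{tropical} if there is a bijection $w\mapsto w'$ between generic weights such that $v_w\circ\phi=v_{w'}$, and if for each $w$ the map $\iota_w:M'\to M$ sending $a$ to the initial exponent of $\phi(z^a)$ is an isometry. An isomorphism $U'_\sigma\to U_\sigma$ is tropical if its extension to fractions is. An isomorphism $\rho:\cU'\to\cU$ over $\Zt$ is \emph{canonical} if it is tropical over $\mathbb{Q}(t)$ and every $\rho(z^a)$ has initial coefficient $1$ for every generic $w$.
\end{defn}

A tropical isomorphism preserves $\preceq$, and it transforms the initial exponent of any element by $\iota_w$. A canonical isomorphism also preserves initial coefficients, so it sends minimal theta functions to minimal theta functions. Composites and inverses of canonical isomorphisms are canonical.

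\begin{lem}\label{trop}
Over $\C$, the following maps are tropical: every isomorphism $U'_\tau\to U_\tau$, every Poisson isomorphism $U'_1\to U_1$, and, when $\Lambda$ and $\Lambda'$ are nondegenerate, every isomorphism $D'_\tau\to D_\tau$.
\end{lem}
\pf Let $\phi$ be such a map and let $w$ be generic. Put $v=v_w\circ\phi$ and $w'(a)=v(z^a)$. Suppose that $w'(a)=0$ for some $a\ne0$. If $a\in\ker\Lambda'$, then $z^a$ is a nonscalar unit of the upper cluster algebra. Its image is then a nonscalar monomial, whose value is nonzero. So we may choose $b$ with $\Lambda'(b,a)\neq0$.

The residue field of $v$ is $\C$, so $v(z^a-\lambda)>0$ for some $\lambda\in\C^*$. In the quantum case, conjugation by $z^b$ gives $v(\tau^{2\Lambda'(b,a)}z^a-\lambda)>0$. This is impossible, as $\tau$ is not a root of unity. In the Poisson case $v_w$, and hence $v$, satisfies
\begin{equation}\label{pval}
v(\{f,h\})\ge v(f)+v(h).
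\end{equation}
This fails for $f=z^b$ and $h=z^a-\lambda$. Hence $w'$ is injective and $v=v_{w'}$. The same argument applies to $\phi^{-1}$, so $w\mapsto w'$ is bijective. Comparing initial terms in the commutation relation, or in the bracket, of $\phi(z^a)$ and $\phi(z^b)$ shows that $\iota_w$ is an isometry. \epf

From now on $F$ is algebraically closed, and its characteristic does not divide the order of the torsion subgroup of $M/Y$ or of $M'/Y'$. An element $\alpha\in\Hom(M,F^*)$ acts on $T_\sigma$ by $z^a\mapsto\alpha(a)z^a$. The subgroup $G=\Hom(M/Y,F^*)$ preserves $U_\sigma$.

\begin{lem}\label{grading}
The automorphisms of $U_\sigma$ that fix every generic valuation are the elements of $G$. Consequently, a tropical isomorphism $U'_\sigma\to U_\sigma$ maps each homogeneous component onto a homogeneous component.
\end{lem}
\pf Such an automorphism rescales every minimal element. Since it rescales the $x_i$, it is given by some $\alpha\in\Hom(M,F^*)$. Since it rescales $\tilde x_k$, we have $\alpha(y_k)=1$. A tropical isomorphism therefore conjugates $G'$ onto $G$, and by our assumption on $F$ the eigenspaces of these groups are the homogeneous components. \epf

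The next result is the main step. Note that $\sigma$ is arbitrary.

\begin{prop}\label{lift}
Every tropical isomorphism $\phi:U'_\sigma\to U_\sigma$ can be written uniquely as $\rho_\sigma\circ\alpha$, where $\alpha\in G'$ and $\rho_\sigma$ is the specialization of a canonical isomorphism $\rho$. The maps $\phi$ and $\rho$ induce the same bijection $w\mapsto w'$.
\end{prop}
\pf We first define $\rho$ on each of the tori $\cT'_j$, where $j=0$ or $j\in K'$. Denote the monomials of $\cT'_j$ by $z_j^a$. If $z_j^a$ is a cluster monomial, then $\phi(z_j^a)$ is minimal, so it is a multiple of a minimal theta function $\vartheta_j(a)$. The elements $\vartheta_j(a)\vartheta_j(b)$ and $\vartheta_j(a+b)$ of $\cU$ have the same Newton polytope, since this is so after specialization. By minimality the first is a multiple of the second. Since $\iota_w$ is an isometry, comparing initial terms gives
$$\vartheta_j(a)\vartheta_j(b)=t^{\Lambda'_j(a,b)}\vartheta_j(a+b),$$
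where $\Lambda'_j$ is the form of $\cT'_j$. Hence $z_j^a\mapsto\vartheta_j(a)$ extends to an embedding $\rho_j$ of the division ring of $\cU'$ in that of $\cU$. For every generic $w$, the initial term of $\rho_0(z^a)$ is $z^{\iota_w(a)}$. Indeed, this holds for cluster monomials, and so for all monomials by multiplicativity. In particular $v_w\circ\rho_0=v_{w'}$.

Next we show that
\begin{equation}\label{incl}
\cU\subseteq\rho_j(\cT'_j).
\end{equation}
Given $g\in M$, choose a cluster monomial $z_j^a$ such that $f=z_j^a\phi^{-1}(\theta_g)$ is a linear combination of cluster monomials of $\cT_j'$. The exponents of cluster monomials are the lattice points of a convex cone. So the elements $h\in U'_\sigma$ with $h\preceq f$ are spanned by the cluster monomials $z_j^b$ with $b$ in the Newton polytope of $f$. Applying $\phi$, we see that the theta functions $\theta\preceq\phi(f)$ are exactly the corresponding $\vartheta_j(b)$. Now $\vartheta_j(a)\theta_g\in\cU$ has the same Newton polytope as $\phi(f)$. By Lemma \ref{minimal}(1) it is a $\Zt$-linear combination of these $\vartheta_j(b)$, and (\ref{incl}) follows.

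We claim that $\rho_k=\rho_0$ for $k\in K'$. The two maps agree on $x'_i$ for $i\ne k$, so it remains to consider $\theta=\rho_k(\tilde x'_k)$. Apply the previous paragraph to $\theta$, with $j=0$ and $z^a=x'_k$. It shows that $\rho_0(x'_k)\theta$ is a linear combination of the $\vartheta_0(b)$, with $b$ on the segment from $e'_k+a'_k$ to $e'_k+a'_k+y'_k$. Both endpoints occur, since they do after specialization. The product is homogeneous, so Lemma \ref{grading} shows that all the $b$ that occur are congruent modulo $Y'$. As $y'_k$ belongs to a basis of $Y'$, only the endpoints occur. Thus
$$\theta=c_1\,\rho_0(z^{a'_k})+c_2\,\rho_0(z^{a'_k+y'_k})$$
with $c_1,c_2\in\Zt$. We can choose $w$ so that $w'(y'_k)$ has either sign. Hence each $c_i$ is an initial coefficient of $\theta$, and so $c_1=c_2=1$. This proves the claim. Writing $\rho=\rho_0$, we deduce from (\ref{upper}) and (\ref{incl}) that $\cU\subseteq\rho(\cU')$.

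The same construction, applied to $\phi^{-1}$, gives a map $\rho'$ with $\cU'\subseteq\rho'(\cU)$. The element $\rho^{-1}(x_i)$ of $\cU'$ has the same initial terms as the minimal theta function $\rho'(x_i)$, so they are equal. Hence $\rho'=\rho^{-1}$ and $\rho(\cU')=\cU$. Thus $\rho$ is canonical. The automorphism $\rho_\sigma^{-1}\phi$ rescales each $x_i'$, so it lies in $G'$ by Lemma \ref{grading}. Finally, in any such factorization $\rho(x'_i)$ must be the theta function proportional to $\phi(x'_i)$, which gives uniqueness. \epf

\noindent{\bf Proof of Theorem \ref{main3}.} If $\rho$ is canonical, then $\rho_1$ is a Poisson isomorphism, because the bracket is a limit of commutators. By Lemma \ref{trop} and Proposition \ref{lift}, the map
\begin{equation}\label{bij}
\rho_\tau\circ\alpha\longmapsto\rho_1\circ\alpha
\end{equation}
is therefore a bijection from $\Iso(U'_\tau,U_\tau)$ to $\PIso(U'_1,U_1)$. For $\alpha\in G$, the element $\rho_\sigma^{-1}\alpha\rho_\sigma$ of $G'$ multiplies $x'_i$ by the value of $\alpha$ on the degree of $\rho(x'_i)$. It is thus independent of $\sigma$, and so (\ref{bij}) is compatible with composition. \epf

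To treat the closures of leaves, we need to know what $\rho$ does to the remaining theta functions.

\begin{lem}\label{triangular}
If $\rho$ is canonical, then there is a bijection $\beta:M'\to M$ such that
$$\rho(\theta'_h)=\theta_{\beta(h)}+\sum_g c_g\theta_g,$$
where the sum is over $g\ne\beta(h)$ with $g\equiv\beta(h)\pmod Y$ and $\theta_g\preceq\theta_{\beta(h)}$. The bijection attached to $\rho^{-1}$ is $\beta^{-1}$.
\end{lem}
\pf Each $\theta_g$ that occurs in $\rho(\theta'_h)$ satisfies $\theta_g\preceq\rho(\theta'_h)$. For at least one such $g$, the function $\theta'_h$ occurs in $\rho^{-1}(\theta_g)$, and then $\rho(\theta'_h)\preceq\theta_g$ as well. Distinct theta functions have distinct Newton polytopes, so this $g$ is unique; call it $\beta(h)$. Its coefficient is $1$ by comparison of initial terms. The congruences follow from Lemma \ref{grading}, applied over an algebraic closure of $\mathbb{Q}(t)$. The last statement holds because the characterization of $\beta(h)$ is symmetric in the two seeds. \epf

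\section{Bimodules of rank one}\label{bimod}

In this section we assume that our two good seeds are locally acyclic and that $\Lambda$ and $\Lambda'$ are nondegenerate. We need two consequences of local acyclicity \cite{Mul,BMRS}. The classical cluster algebra over $\Z$ is generated by a finite set of cluster variables and inverses of frozen variables. Over any field it is equal to the upper cluster algebra, and hence to $U_1$, which lies between the two. We drop the subscript $\tau$, writing $U\subseteq T\subseteq D$.

\begin{thm}\label{rankone}
Suppose that $U$ is simple. Let $N$ be a $U$--$U'$-bimodule which is finitely generated, torsion-free and of rank one on each side. Then $N$ is isomorphic to $U$, with the right action given by an isomorphism $U'\to U$.
\end{thm}

We may identify $N$ with a left ideal of $U$. An element $f\in U'$ acts on $D\otimes_UN=D$ as right multiplication by some $\phi(f)\in D$. The map $\phi$ extends to an embedding of $D'$ in $D$. The space $N\phi(D')$ is one-dimensional over $D'$, so nonzero elements of $U$ act bijectively on it, and it equals $D$. Thus $\phi:D'\to D$ is an isomorphism. It is tropical by Lemma \ref{trop}.

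\begin{lem}\label{root}
There is a canonical isomorphism $\rho$ inducing the same bijection $w\mapsto w'$ as $\phi$.
\end{lem}
\pf Choose nonzero elements $n_1,\dots,n_r$ that generate $N$ on both sides. Let $x$ and $x'$ run over the quantum counterparts of the two finite generating sets above. Write
\begin{equation}\label{rels}
n_i\phi(x')=\sum_ju_{ij}n_j,\qquad xn_i=\sum_jn_j\phi(u'_{ij}),
\end{equation}
with $u_{ij}\in U$ and $u'_{ij}\in U'$ depending on $x'$ and $x$. Write each $\phi(x'_i)$ as a fraction of elements of $T$. Choose a finitely generated subring $B$ of $\C$ that contains the coefficients of the $u_{ij}$ and $u'_{ij}$ in the theta bases, and in which the following are units: $\tau$ and $\tau-1$, the orders of the torsion subgroups of $M/Y$ and $M'/Y'$, and the nonzero coefficients of the $n_i$ and of the chosen numerators and denominators.

The equation $\xi+\eta=1$ has only finitely many solutions in units of $B$ \cite{Lang}. So there is a prime $\ell$, not dividing $2dd'\det\Lambda\det\Lambda'$, such that $\tau^\ell-1$ lies in a maximal ideal $\mathfrak{m}$ of $B$. Choose a valuation ring of $\C$ dominating $B_{\mathfrak m}$. Its residue field $F$ satisfies the assumptions of \S\ref{iso}, and the image $\zeta\in F$ of $\tau$ has order $\ell$.

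Extend this valuation to $D$ and $D'$ by taking the least value of the coefficients of a Laurent polynomial. The residue division rings are $D_\zeta$ and $D'_\zeta$. Each $\phi(z^a)$ is a unit for this valuation, and for every generic $w$ its residue has initial exponent $\iota_w(a)$. These residues are therefore linearly independent over $F$. It follows that $\phi$ respects the extended valuations and induces an isomorphism $\ov\phi:D'_\zeta\to D_\zeta$ with the same maps $\iota_w$. The relations (\ref{rels}) pass to residues.

By the choice of $\ell$, the map $z^a\mapsto z^{\ell a}$ identifies the field $D_1$ over $F$ with the centre of $D_\zeta$. The two terms of an exchange relation commute up to $\zeta^{2d}$, a primitive $\ell$th root of unity, so the $\ell$th power of their sum is the sum of their $\ell$th powers. By induction, our identification sends each classical cluster variable to the $\ell$th power of the quantum one (compare \cite{NTY}). Hence, for every seed, it sends the classical Laurent polynomial ring onto the centre $Z$ of the quantum torus $Q\subseteq D_\zeta$ of that seed. Let $\psi:D'_1\to D_1$ be the restriction of $\ov\phi$ to the centres.

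The nonzero $Z$-module $\sum_iQ\ov{n_i}$ is finitely generated. By (\ref{rels}) it is stable under multiplication by the central element $\ov\phi(x')^\ell$. This element is thus integral over $Z$, and so it lies in $Z$. As this holds for every seed and every generator $x'$, we obtain $\psi(U'_1)\subseteq U_1$. The second relation in (\ref{rels}) gives the reverse inclusion. Thus $\psi:U'_1\to U_1$ is an isomorphism over $F$ with the same maps $\iota_w$ as $\phi$. It is therefore tropical, with the same bijection $w\mapsto w'=w\circ\iota_w$, and Proposition \ref{lift} gives $\rho$. \epf

\noindent{\bf Proof of Theorem \ref{rankone}.} Using $\rho_\tau$ to identify $U'$ with $U$, we may assume that $\phi$ is an automorphism of $D$ fixing every generic valuation. The space
$$V=\{f\in TN: f\preceq n_1\}\subseteq T$$
is nonzero and finite-dimensional. The operators $f\mapsto x_i^{-1}f\phi(x_i)$ are injective and preserve $V$. They commute, because $x_ix_j$ and $x_jx_i$ are proportional. Let $e$ be a common eigenvector. Then $e\phi(x_i)e^{-1}$ is a multiple of $x_i$ for each $i$. After replacing $N$ by $Ne^{-1}\subseteq D$, we may therefore assume that $\phi$ is given by some $\alpha\in\Hom(M,\C^*)$. Choosing nonzero $u\in N\cap U$ and $u'\in U$ with $Nu'\subseteq U$, we have
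\begin{equation}\label{equiv}
u\,\alpha(U)\,u'\subseteq U.
\end{equation}

We claim that $\alpha(y_k)\in\tau^{2d\Z}$ for each $k\in K$. Grade $T$ by $e_k^*$, and let $T^0$ be the component of degree zero. The element $\tilde x_k=(1+\tau^dz^{y_k})z^{a_k}$ has degree $-1$. Since $U\subseteq\bigoplus_jT^0\tilde x_k^{\,j}$, the component of degree $-j$ of any element of $U$ lies in $T^0\tilde x_k^{\,j}$.

Write $y_k=\kappa y$, with $y$ primitive and $\kappa\ge1$. For $\lambda\in\C^*$, the element $z^y-\lambda$ is central in $T^0$ and the corresponding quotient is a domain. For a nonzero homogeneous element $h=h_0x_k^j$, with $h_0\in T^0$, let $\nu(h)$ be the total multiplicity in $h_0$ of the factors $z^y-\lambda$ with $\lambda^\kappa\in-\tau^{d+2d\Z}$. Conjugation by $x_k$ multiplies $z^{y_k}$ by $\tau^{-2d}$, so it permutes these factors up to scalars. Hence $\nu(hh')=\nu(h)+\nu(h')$. We have $\nu(\tilde x_k)=\kappa$.

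Let $u_0$ and $u_0'$ be the lowest components of $u$ and $u'$, and let $j_0$ be the sum of their degrees. By (\ref{equiv}), we have $u_0\alpha(\tilde x_k)^ju'_0\in T^0\tilde x_k^{\,j-j_0}$ for all large $j$. Therefore
$$\nu(u_0)+j\,\nu(\alpha(\tilde x_k))+\nu(u'_0)\ge\kappa(j-j_0).$$
This forces $\nu(\alpha(\tilde x_k))>0$, which is the claim.

Conjugation by $x_k$ multiplies $z^{y_k}$ by $\tau^{-2d}$ and fixes the other $z^{y_j}$. So, after multiplying $N$ on the right by a monomial, we may assume that $\alpha\in G$. Then $\alpha(U)=U$, and $N$ is a $U$-subbimodule of $D$. The ideal $N\cap U$ is nonzero, so $U\subseteq N$. The ideal $\{f\in U:fN\subseteq U\}$ is nonzero because $N$ is finitely generated on the right, so $N\subseteq U$. \epf

\section{The seed of a Cauchon diagram}\label{seed}

In this section we show that the algebras $A(P)$ and $S(P)$ and their classical counterparts are spanned by theta functions. We fix a Cauchon diagram $C$ and write $M=M_C$ and $L=L_C$.

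Let $K$ be the set of white squares $s$ that have a white square to their right and a white square below them. Call the nearest such squares $s'$ and $s''$. The set $K$ indexes the bounded faces of the graph of $C$, with $s$ as the northwest corner of its face. This face is bounded by two paths from $s'$ to $s''$: the \emph{hook} $s'\to s\to s''$, and a \emph{staircase} whose inner vertices lie strictly southeast of $s$. An edge that meets an inner vertex and is not on the staircase either enters from the right or leaves downwards. Put
$$y_s=\wt(\text{staircase})-\wt(\text{hook}),$$
and define $\mu_s:M\to\Z$ by
$$\mu_s(\ve_u)=\begin{cases}1&\text{if $u$ is an inner vertex of the staircase,}\\-1&\text{if }u=s,\\0&\text{otherwise.}\end{cases}$$

\begin{lem}\label{face}
Let $s\in K$.
\begin{enumerate}
\item We have $\Lambda(y_s,\,\cdot\,)=2\mu_s$.
\item Each $p_{ij}$ is a sum of monomials $z^a$ with $\mu_s(a)\ge0$ and binomials $z^a+z^{a+y_s}$ with $\mu_s(a)=-1$.
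\end{enumerate}
\end{lem}
\pf The vector $y_s$ is the alternating sum of the $\ve_u$ over the corners $u$ of the face, with sign $-1$ at $s$. Split $\Lambda$ into its row part and its column part. For the row part group the corners along horizontal sides, and for the column part group them along vertical sides. Consider a side whose left or top endpoint has sign $\epsilon$. Its contribution to $\Lambda(y_s,\ve_u)$ is $\epsilon$ if $u$ is an endpoint, $2\epsilon$ if $u$ lies between the endpoints, and $0$ otherwise. We have $\epsilon=-1$ for the two sides of the hook and $\epsilon=1$ for each side of the staircase. Summing gives (1).

Now let $\gamma$ be a path from a source to a sink. The coefficient of $\ve_u$ in $\wt(\gamma)$ is the number of vertical edges of $\gamma$ leaving $u$ minus the number entering $u$. The sum of these coefficients over a maximal run of $\gamma$ along inner vertices of the staircase telescopes. It is nonnegative unless the run is entered from above and is left horizontally. This happens only if $\gamma$ contains the whole staircase, and then $\gamma$ avoids $s$. The vertex $s$ contributes negatively to $\mu_s(\wt(\gamma))$ only if $\gamma$ contains the hook, and then $\gamma$ avoids the inner vertices. So $\mu_s(\wt(\gamma))$ is $-1$ in these two cases and is nonnegative otherwise. Exchanging the hook and the staircase pairs off the exceptional paths, which gives (2). \epf

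\begin{prop}\label{cluster}
There is a basis $\{e_s\}$ of $M$ which, with $\Lambda$ and the $y_s$, forms a good locally acyclic seed such that $U_1=\co(X_C^\circ)$. Moreover $p_{ij}\in\cU$ for all $i,j$.
\end{prop}
\pf By Galashin and Lam \cite[Theorem 3.5]{GaL}, the ring $\co(X_C^\circ)$ is the cluster algebra of the quiver dual to our graph, whose mutable vertices are the bounded faces. This quiver is locally acyclic \cite{MS1} and has a reddening sequence \cite{FS}. We transport the cluster structure by the twist automorphism of Muller and Speyer \cite{MS2}. By their description of the boundary measurement map, the initial cluster variables then become monomials $x_s=z^{e_s}$, where $\{e_s\}$ is a basis of $M$, and the ratio of the two terms of an exchange relation becomes the weight of the face. Thus $\tilde x_s=z^a+z^{a+y_s}$ for some $a$ with $e_s^*(a)=-1$, and $e_s^*(y_s)=0$.

We claim that $\mu_s=e_s^*$. For $u\ne s$, the element
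$$\{x_u,\tilde x_s\}-\Lambda(e_u,a)x_u\tilde x_s=\Lambda(e_u,y_s)z^{e_u+a+y_s}$$
is regular on $X_C^\circ$. But the components of negative $e_s^*$-degree of a regular function are divisible by $1+z^{y_s}$. Hence $\Lambda(e_u,y_s)=0$. Since $\mu_s$ is primitive, Lemma \ref{face}(1) gives $\mu_s=\pm e_s^*$. Let $(i,j)$ be an inner vertex of the staircase of $s$. Then $p_{ij}$ has a nonzero component of $\mu_s$-degree $1$. This component is not divisible by $1+z^{y_s}$, since $\ve_s$ appears in $y_s$ but in no exponent of $p_{ij}$. So the sign is positive.

Thus (\ref{compat}) holds with $d=2$. The quiver of our seed agrees with the dual quiver up to reversal of connected components, which affects neither of the two properties quoted. Finally, Lemma \ref{face}(2) shows that $p_{ij}\in\cT_s$ for each $s\in K$, so $p_{ij}\in\cU$ by (\ref{upper}). \epf

Let $E$ run over the components of the divisor $X_C\setminus X_C^\circ$, and let $v_E$ be the order of vanishing along $E$. Put
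$$\Xi=\{g\in M:v_E(\theta_g)\ge0\text{ for all }E\},$$
and let $A_\sigma\subseteq U_\sigma$ be the span of the $\theta_g$ with $g\in\Xi$.

\begin{prop}\label{hprime}
Each $v_E$ has the form $v_w$ for some $w=w_E:M\to\Z$. We have $A_1=\co(X_C)$ and $A_\tau=\pi_C(R)$.
\end{prop}
\pf The divisor $E$ is an $\hc$-stable Poisson subvariety of a normal variety. So $v_E$ is $\hc$-invariant and satisfies (\ref{pval}). Put $w(a)=v_E(z^a)$. If $v_E\ne v_w$, choose $f\in T_1$ with $v_E(f)>v_w(f)$ and with as few terms as possible. It has at least two terms, and they all have the same value. The elements of $\hc$ and the operators $z^{-b}\{z^b,\,\cdot\,\}$ act diagonally on monomials and do not decrease $v_E$. By the choice of $f$, each of them acts on all the terms of $f$ by the same scalar. So the difference of two exponents of $f$ is a nonzero element of $L$ of trivial $\hc$-weight. This is impossible, because $\hc$ is transitive on $\Hom(L,\C^*)$ by Theorem \ref{quantum}(1).

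By Lemma \ref{minimal}(1), $A_\sigma$ is the subalgebra of $U_\sigma$ on which all the $v_{w_E}$ are nonnegative. Normality gives $A_1=\co(X_C)$. The Newton polytope of $p_{ij}$ does not depend on $\sigma$, so $\pi_C(R)\subseteq A_\tau$.

Grade the torus by giving each $\ve_s$ degree one. Then the $p_{ij}$ have degree one and the theta functions are homogeneous. For transcendental $\tau$, the span of the products of $r$ of the $p_{ij}$ has dimension at least as large as it has at $t=1$. At $t=1$ this dimension is the number of elements of $\Xi$ of degree $r$. By Theorem \ref{quantum}(2) the same lower bound holds for our $\tau$, and so $\pi_C(R)=A_\tau$. \epf

We now pass to primitive quotients. By (\ref{compat}), $L$ is a saturated sublattice consisting of frozen vectors, and $L\cap Y=0$. The lattice $\ov M=M/L$ therefore carries a seed with the same quiver and a nondegenerate form. Let $\ov{\cU}$ be its upper cluster algebra. By Theorem \ref{basis}(1), we have $z^b\theta_g=\theta_{g+b}$ for $b\in L$, and the projection of tori sends $\theta_g$ to $\theta_{\ov g}$. Hence
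$$\ov U_\sigma=U_\sigma/(z^b-1:b\in L).$$
The image $\ov A_\sigma$ of $A_\sigma$ is spanned by the theta functions indexed by the image $\ov\Xi$ of $\Xi$.

\begin{lem}\label{lower}
Suppose that $\ov g\in\ov\Xi$, that $\ov h\equiv\ov g\pmod{\ov Y}$ and that $\theta_{\ov h}\preceq\theta_{\ov g}$. Then $\ov h\in\ov\Xi$.
\end{lem}
\pf Choose lifts $g\in\Xi$ and $h\in g+Y$. The projection is injective on $g+Y\otimes\mathbb{R}$, which contains both Newton polytopes. So $\theta_h\preceq\theta_g$, and $h\in\Xi$. \epf

\begin{prop}\label{quotient}
Let $P=P_{C,1}$ and $\Omega=\Omega(P)$. Then $\Omega$ is a symplectic leaf, and
$$A(P)=\ov A_\tau,\qquad S(P)=\ov U_\tau,\qquad\co(\ov\Omega)=\ov A_1,\qquad\co(\Omega)=\ov U_1.$$
The algebra $S(P)$ is simple, and it is obtained from $A(P)$ by inverting one normal element. If $\ov\Omega$ is normal, then $A(P)$ is the subalgebra of $S(P)$ on which finitely many of the valuations $v_w$ are nonnegative.
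\end{prop}
\pf The identities for $A(P)$, $\co(\Omega)$ and $\co(\ov\Omega)$ follow from Propositions \ref{cluster} and \ref{hprime}. So $\Omega$ is an irreducible Poisson subvariety of $X_C^\circ$ whose dimension is the rank of $\Lambda$. All leaves in $X_C^\circ$ have this dimension and are locally closed, so $\Omega$ is a single leaf.

The function $c$ of Theorem \ref{classical} is a unit of $U_1$. Up to a scalar it is therefore a monomial with frozen exponent, and we also write $c$ for the corresponding quantum monomial. Conjugation by $c$ rescales each theta function, and $v_E(c)>0$ for all $E$. Thus $c$ is normal in $\ov A_\tau$, and $\ov U_\tau=\ov A_\tau[c^{-1}]$.

Let $u$ be any nonzero normal element of $\ov A_\tau$. Conjugation by $u$ preserves $\ov A_\tau$ and fixes all valuations. For large $j$ it therefore rescales the minimal elements $c$, $c^jx_i$ and $c^j\tilde x_k$. Hence it rescales each $x_i$, and since the form on $\ov M$ is nondegenerate, $u$ is a multiple of a monomial $z^b$. It also rescales each $\tilde x_k$, so $b$ is frozen. Thus $u$ is a unit of $\ov U_\tau$, and $S(P)=\ov U_\tau$. A nonzero prime ideal of $S(P)$ would contain such a unit by Theorem \ref{quantum}(3), so $S(P)$ is simple.

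Finally, suppose that $\ov\Omega$ is normal. The components of the divisor $c=0$ in $\ov\Omega$ are Poisson subvarieties. As in Proposition \ref{hprime}, their valuations have the form $v_w$; the action of $\hc$ is not needed now, since the form is nondegenerate. These valuations cut out $\ov A_1$ in $\ov U_1$. So they cut out the set $\ov\Xi$, and hence they cut out $\ov A_\tau$ in $\ov U_\tau$. \epf

\section{Isomorphisms and equivalences of primitive quotients}\label{proofs}

In this section we prove Theorems \ref{main1} and \ref{main2}. For each primitive ideal we fix an element of $\hc$ that carries it to some $P_{C,1}$, and we use this element to identify both the quotients and the leaves. We may thus assume that $P$ and $P'$ are as in Proposition \ref{quotient}.
\vskip 2mm

\noindent{\bf Proof of Theorem \ref{main1}.} The bijection for $S(P')$ and $S(P)$ is given by Theorem \ref{main3} and Proposition \ref{quotient}.

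An isomorphism $A(P')\to A(P)$ preserves normal elements, so it extends uniquely to an isomorphism $S(P')\to S(P)$. A Poisson isomorphism between the closures restricts to one between the leaves, since a leaf is the locus of its closure where the bracket has maximal rank. It is therefore enough to show that the condition
\begin{equation}\label{cond}
\rho_\sigma\alpha(\ov{A'}_\sigma)=\ov A_\sigma
\end{equation}
on a pair $(\rho,\alpha)$ does not depend on $\sigma$. The automorphism $\alpha$ rescales theta functions, so it plays no role. Let $\beta$ be the bijection of Lemma \ref{triangular}. If (\ref{cond}) holds, then that lemma, applied to $\rho$ and $\rho^{-1}$, gives $\beta(\ov{\Xi'})=\ov\Xi$. Conversely, this equality implies (\ref{cond}) by Lemmas \ref{triangular} and \ref{lower}. The equality does not involve $\sigma$, so we are done. \epf

By Rickard's theorem \cite{Ric}, derived equivalent algebras $A$ and $A'$ admit a \emph{two-sided tilting complex}. This is a complex $X$ of $A$--$A'$-bimodules, perfect on each side, which has an inverse $X^\vee$ for the derived tensor product.

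\begin{lem}\label{tilt}
Let $A$ and $A'$ be noetherian domains of finite Gelfand--Kirillov dimension, and let $X$ be a two-sided tilting complex. In each $H^i(X)$, the left and right torsion submodules coincide and have nonzero annihilators. Exactly one $H^i(X)$ is not torsion, and it has rank one on each side.
\end{lem}
\pf Let $H$ be a bimodule that is finitely generated on both sides, with annihilators $J\subseteq A$ and $J'\subseteq A'$. Then $H$ is torsion on the left if and only if $J\ne0$, and similarly on the right. Also $\GK(A/J)=\GK(A'/J')$ by \cite[Chapter 5]{KL}. Since $X$ is invertible, its cohomology is not torsion on either side, so $\GK A=\GK A'$. Proper factors of $A$ and $A'$ have smaller dimension, so $H$ is torsion on the left if and only if it is torsion on the right. Applying this to the two torsion submodules of $H^i(X)$ gives the first statement.

Let $D$ and $D'$ be the division rings of fractions. Nonzero elements of $A'$ act injectively, and so bijectively, on the finite-dimensional $D$-spaces $D\otimes_AH^i(X)$. Hence
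$$D\cong D\otimes_AX\otimes^{\mathbf L}_{A'}X^\vee\cong(D\otimes_AX\otimes_{A'}D')\otimes_{D'}(D'\otimes_{A'}X^\vee).$$
By the K\"unneth formula, the total left ranks of the cohomology of $X$ and of $X^\vee$ have product $1$. The same holds on the right. \epf

\noindent{\bf Proof of Theorem \ref{main2}.} Write $A,A',S,S'$ for the four algebras. Conditions (3) and (4) are equivalent by Theorem \ref{main1}, and clearly (3) implies (2) and (2) implies (1). Let $X$ be a two-sided tilting complex between $S$ and $S'$. These algebras are simple, so by Lemma \ref{tilt} the complex $X$ is a shift of a torsion-free bimodule of rank one on each side. By Theorem \ref{rankone}, this bimodule is given by an isomorphism. In particular, (1) implies (3).

Now suppose that $A$ and $A'$ are derived equivalent. Lemma \ref{tilt} gives an $A$--$A'$-bimodule $N$ which is finitely generated, torsion-free and of rank one on each side. Write $S=A[c^{-1}]$ and $S'=A'[c'^{-1}]$. The bimodule $N/Nc'$ has left rank zero, so it is killed by a nonzero ideal of $A$. Since $S$ is simple, this ideal contains a power of $c$. Thus $c^jN\subseteq Nc'$ for large $j$, and similarly $Nc'^j\subseteq cN$. It follows that $S\otimes_AN=N\otimes_{A'}S'$. This is an $S$--$S'$-bimodule to which Theorem \ref{rankone} applies, so $S\cong S'$.

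More precisely, we can identify $S'$ with $S$ in such a way that $N$ is an $A$--$A'$-subbimodule of $S$. Let $v$ be a real valuation of $S$ which is nonnegative on $A$. It is bounded below on $N$, since $N$ is finitely generated over $A$. For $0\neq u\in N$ and $f\in A'$ we have $uf^j\in N$ for all $j\geq0$, so $v(f)\ge0$. By symmetry, a valuation is nonnegative on $A$ if and only if it is nonnegative on $A'$. If both closures are normal, Proposition \ref{quotient} now gives $A=A'$. For a primitive $\hc$-prime we have $L_C=0$, so the closure of the leaf is $X_C$, which is normal. \epf

The two theorems together determine the \emph{derived Picard group} of $S(P)$, that is, the group of isomorphism classes of two-sided tilting complexes from $S(P)$ to itself.

\begin{cor}
Let $\Omega=\Omega(P)$. The derived Picard group of $S(P)$ is isomorphic to $\Z\times({\rm Symp}(\Omega)/\Gamma)$, where ${\rm Symp}(\Omega)$ is the group of algebraic symplectomorphisms of $\Omega$ and $\Gamma$ is a normal subgroup isomorphic to the lattice $\co(\Omega)^*/\C^*$.
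\end{cor}
\pf By Theorem \ref{main2}, the group is the product of the shifts and the outer automorphism group. The units of $S(P)$ and of $\co(\Omega)$ are the multiples of the monomials with frozen exponent, and only the scalars are central in $S(P)$. Let $\Gamma$ be the image of the group of inner automorphisms under the isomorphism of Theorem \ref{main1}. \epf

\section{Concluding remarks and open questions}

We end with the limits of the method. Theorem \ref{main3} is not tied to type $A$. For example, the quantum double Bruhat cells of a simply laced group are skew-symmetric quantum upper cluster algebras \cite{GY} with reddening sequences \cite{SW}, so their automorphism groups are the Poisson automorphism groups of the classical cells. Skew-symmetry entered through Theorem \ref{basis}, which rests on the positivity of quantum theta functions.

\begin{quest}
Does Theorem \ref{main3} hold for skew-symmetrizable seeds?
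\end{quest}

In the last part of Theorem \ref{main2} we recovered $A(P)$ from the valuations that are nonnegative on it, and this is why normality was required.

\begin{quest}
Are derived equivalent primitive quotients of quantum matrices always isomorphic?
\end{quest}

Our classification is geometric, and it does not give a rule for comparing two diagrams directly. By Proposition \ref{lift}, an isomorphism of leaves sends the cluster variables of one diagram to multiples of minimal theta functions of the other. We do not know whether these can always be reached by mutation.

\begin{quest}
If two Cauchon diagrams have isomorphic symplectic leaves, must their quivers be mutation equivalent?
\end{quest}

\begin{thebibliography}{99}

\bibitem{BCL} J. Bell, K. Casteels and S. Launois, {\em Enumeration of $\hc$-strata in quantum matrices with respect to dimension}, J. Combin. Theory Ser. A {\bf 119} (2012).

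\bibitem{BL} J. Bell and S. Launois, {\em On the dimension of $H$-strata in quantum algebras}, Algebra Number Theory {\bf 4} (2010).

\bibitem{BLL} J. Bell, S. Launois and J. Lutley, {\em An automaton-theoretic approach to the representation theory of quantum algebras}, Adv. Math. {\bf 223} (2010).

\bibitem{BLN} J. Bell, S. Launois and N. Nguyen, {\em Dimension and enumeration of primitive ideals in quantum algebras}, J. Algebraic Combin. {\bf 29} (2009).

\bibitem{BK} A. Belov-Kanel and M. Kontsevich, {\em Automorphisms of the Weyl algebra}, Lett. Math. Phys. {\bf 74} (2005).

\bibitem{BMRS} A. Benito, G. Muller, J. Rajchgot and K. E. Smith, {\em Singularities of locally acyclic cluster algebras}, Algebra Number Theory {\bf 9} (2015).

\bibitem{BZ} A. Berenstein and A. Zelevinsky, {\em Quantum cluster algebras}, Adv. Math. {\bf 195} (2005).

\bibitem{BRT} Yu. Berest, A. Ramadoss and X. Tang, {\em The Picard group of a noncommutative algebraic torus}, J. Noncommut. Geom. {\bf 7} (2013).

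\bibitem{BGY} K. A. Brown, K. R. Goodearl and M. Yakimov, {\em Poisson structures on affine spaces and flag varieties. I. Matrix affine Poisson space}, Adv. Math. {\bf 206} (2006).

\bibitem{Cas} K. Casteels, {\em Quantum matrices by paths}, Algebra Number Theory {\bf 8} (2014).

\bibitem{Cau} G. Cauchon, {\em Spectre premier de $O_q(M_n(k))$: image canonique et s\'eparation normale}, J. Algebra {\bf 260} (2003).

\bibitem{CMMM} M.-W. Cheung, T. Magee, T. Mandel and G. Muller, {\em Valuative independence and cluster theta reciprocity}, arXiv:2505.09585.

\bibitem{DM} B. Davison and T. Mandel, {\em Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. {\bf 226} (2021).

\bibitem{Dix} J. Dixmier, {\em Quotients simples de l'alg\`ebre enveloppante de $\mathfrak{sl}_2$}, J. Algebra {\bf 24} (1973).

\bibitem{FS} N. Ford and K. Serhiyenko, {\em Green-to-red sequences for positroids}, J. Combin. Theory Ser. A {\bf 159} (2018).

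\bibitem{GaL} P. Galashin and T. Lam, {\em Positroid varieties and cluster algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 56} (2023).

\bibitem{GLL} K. R. Goodearl, S. Launois and T. H. Lenagan, {\em Torus-invariant prime ideals in quantum matrices, totally nonnegative cells and symplectic leaves}, Math. Z. {\bf 269} (2011).

\bibitem{GL} K. R. Goodearl and E. S. Letzter, {\em The Dixmier--Moeglin equivalence in quantum coordinate rings and quantized Weyl algebras}, Trans. Amer. Math. Soc. {\bf 352} (2000).

\bibitem{GY} K. R. Goodearl and M. Yakimov, {\em The Berenstein--Zelevinsky quantum cluster algebra conjecture}, J. Eur. Math. Soc. {\bf 22} (2020).

\bibitem{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, {\em Canonical bases for cluster algebras}, J. Amer. Math. Soc. {\bf 31} (2018).

\bibitem{Hod} T. J. Hodges, {\em Morita equivalence of primitive factors of $U(\mathfrak{sl}(2))$}, Contemp. Math. {\bf 139} (1992).

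\bibitem{HTWZ} H. Huang, X. Tang, X. Wang and J. J. Zhang, {\em Poisson valuations}, arXiv:2309.05511.

\bibitem{KY} S. Keel and T. Y. Yu, {\em The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. {\bf 198} (2023).

\bibitem{KLS} A. Knutson, T. Lam and D. E. Speyer, {\em Positroid varieties: juggling and geometry}, Compos. Math. {\bf 149} (2013).

\bibitem{KL} G. R. Krause and T. H. Lenagan, {\em Growth of algebras and Gelfand--Kirillov dimension}, revised edition, Amer. Math. Soc., Providence, 2000.

\bibitem{Lang} S. Lang, {\em Integral points on curves}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 6} (1960).

\bibitem{Mul} G. Muller, {\em Locally acyclic cluster algebras}, Adv. Math. {\bf 233} (2013).

\bibitem{MS1} G. Muller and D. E. Speyer, {\em Cluster algebras of Grassmannians are locally acyclic}, Proc. Amer. Math. Soc. {\bf 144} (2016).

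\bibitem{MS2} G. Muller and D. E. Speyer, {\em The twist for positroid varieties}, Proc. Lond. Math. Soc. {\bf 115} (2017).

\bibitem{NTY} B. Nguyen, K. Trampel and M. Yakimov, {\em Root of unity quantum cluster algebras and discriminants}, arXiv:2012.02314.

\bibitem{Post} A. Postnikov, {\em Total positivity, Grassmannians, and networks}, arXiv:math/0609764.

\bibitem{Ric} J. Rickard, {\em Derived equivalences as derived functors}, J. London Math. Soc. {\bf 43} (1991).

\bibitem{SW} L. Shen and D. Weng, {\em Cluster structures on double Bott--Samelson cells}, Forum Math. Sigma {\bf 9} (2021).

\bibitem{Sta} J. T. Stafford, {\em Endomorphisms of right ideals of the Weyl algebra}, Trans. Amer. Math. Soc. {\bf 299} (1987).

\bibitem{Tik} A. Tikaradze, {\em Rigidity of quantum algebras}, arXiv:2304.07839.

\bibitem{Yak} M. Yakimov, {\em The Launois--Lenagan conjecture}, J. Algebra {\bf 392} (2013).

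\end{thebibliography}
\end{document}
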